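\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\Poi}{\mathsf{Poi}}
\newcommand{\Bin}{\mathsf{B}}
\newcommand{\Law}{\mathrm{Law}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\sfS}{\mathsf{S}}

\begin{document}

\title{The Exact Competitive Sample Complexity of\\ Profile Maximum Likelihood}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that a symmetric property of a discrete distribution can be estimated from $n$ samples by some method. How many samples does the profile maximum likelihood (PML) plug-in estimator need for it? Acharya et al.~\cite{ADOS17} proved that $O(n^2)$ suffice, and the analysis of Han and Shiragur~\cite{HS21} lowers this to $O(n^{3/2+c})$ for every $c>0$. We show that the answer, for the worst property, is $\Theta(n^{6/5})$. More precisely, if accuracy $\varepsilon$ and failure probability $\delta$ are attainable from $n$ samples, then PML attains accuracy $2\varepsilon$ from $O(n+n^{6/5}/\log^{3/5}(1/\delta))$ samples, whatever the alphabet size. An additive $1$-Lipschitz property shows that this order is exact. We also find the exact order for the joint PML of any fixed number $d$ of distributions, where the exponent is $2(d+2)/(d+4)$. For one distribution, we give a polynomial-time estimator that needs only $O((n\log n)^{6/5})$ samples.

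The upper bounds come from a new inequality for maximum likelihood. Let $A$ be any event for $N$ observations that ignores their order, and let $q$ maximize its probability. Then, conditionally on $A$, the first $n\le N/2$ observations are within relative entropy $O((n/N)^2\log(1/q^N(A)))$ of an i.i.d.\ sample from $q$. For a general $q$, only the factor $n/N$ is available.
\end{abstract}

\tableofcontents

\section{Introduction}
A property of a discrete distribution is symmetric if renaming the symbols does not change it. Entropy, support size, distance to uniformity and the sorted probability vector are the standard examples, and optimal estimators have been designed for such properties one at a time \cite{VV11,JVHW15,WY16,HJW18}. Profile maximum likelihood (PML) \cite{OSVZ04} offers a single procedure for all of them. It finds the distribution under which the observed multiset of frequencies is most likely, and evaluates the property there. The procedure has no tuning parameter and does not look at the property. The basic question about it is how many extra samples this generality costs.

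Acharya, Das, Orlitsky and Suresh \cite{ADOS17} showed that with $N$ samples the PML matches any estimator, up to a factor $2$ in accuracy and a factor $\exp(3\sqrt N)$ in failure probability. An estimator that works with $n$ samples can be repeated on $N/n$ batches, which brings its failure probability down to $\exp(-\Omega(N/n))$. Hence $N=O(n^2)$ samples suffice for the PML, for every symmetric property. Han and Shiragur \cite{HS21} reduced the amplification factor to $\exp(O(N^{1/3+c}))$, so that $N=O(n^{3/2+c})$ suffices for every $c>0$. Han \cite{Han21} then proved that the exponent $1/3$ is tight, so this route ends at $n^{3/2}$. On the other side, the examples of \cite{Han21} force an overhead that is only logarithmic. The true exponent could have been anywhere between $1$ and $3/2$.

We prove that it is $6/5$, with upper and lower bounds that agree up to a constant factor. The result also describes what happens below the accuracy threshold $\varepsilon\approx n^{-1/3}$ of \cite{HS21}. Consider the properties that have an $n$-sample estimator with accuracy $\varepsilon$ and Gaussian failure probability $\exp(-n\varepsilon^2/4)$. For the worst of them, the PML needs
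\begin{align}\label{eq:high_accuracy}
\Theta\left(n+(n/\varepsilon^2)^{3/5}\right)
\end{align}
samples. This is $\Theta(n)$ for $\varepsilon\ge n^{-1/3}$, and it grows polynomially to $\Theta(n^{6/5})$ at $\varepsilon\asymp n^{-1/2}$.

Our contributions are the following.
\begin{enumerate}
\item We determine the competitive sample complexity of the PML up to constants, at every confidence level and for any fixed number of distributions (Theorems \ref{thm:upper} and \ref{thm:lower}).
\item We prove a second-order inequality for the maximum likelihood estimator based on any order-invariant statistic (Theorem \ref{thm:general}). As a consequence, the overhead of the PML at a given distribution is at most of the order of the \emph{square root} of the profile entropy. The earlier bound \cite{HO20} is linear in that entropy.
\item We give a polynomial-time estimator with competitive exponent $6/5$ (Theorem \ref{thm:algorithm}). The best earlier polynomial-time guarantee \cite{CJSS22} yields $3/2+c$.
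\end{enumerate}

\subsection{Our Techniques}
\noindent\textbf{Second-Order Analysis.} Let $\phi$ be the observed profile and $q$ its PML distribution. Let $\nu$ be the law of $N$ samples from $q$, conditioned on having profile $\phi$. Up to the names of the symbols, the first $n$ coordinates of $\nu$ are a random subsample of the data, and on such a subsample the given $n$-sample estimator is accurate. If these coordinates also look like fresh samples from $q$, then $q$ must have nearly the right property value. So we want to bound $a_n=D(\nu_n\|q^n)$.

The chain rule gives $a_n\le (n/N)a_N$ for any $q$, and this recovers the bound $O(n^2)$. We gain a second factor $n/N$ from the fact that $q$ is at least as likely as each of its own reweightings. The idea is that if $a_m$ grew more slowly than $m^2$, then $\nu$ would resemble a mixture of product measures, and a step from $q$ toward one of the components would raise the likelihood. To exhibit a component, we draw about $\sqrt{mN}$ auxiliary observations from the predictive distribution $\Law(X_{m+1}\mid X_1,\dots,X_m)$ and condition on them. The outcome is $a_n\lesssim (n/N)^2a_{N/2}$.

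The quantity $a_N$ can be of order $\sqrt N$. But $a_{N/2}$ is smaller, because the hidden half of the sample smooths all the counts. We show that $a_{N/2}\lesssim N^{1/3}$ by dominating the smoothed laws with piecewise cubic functions. The equation $(n/N)^2N^{1/3}=1$ then gives $N=n^{6/5}$.

\medskip
\noindent\textbf{Overfitting.} There is room for about $N^{1/3}$ probabilities that $N$ samples can tell apart. For such a distribution, we show that the PML stays close to the empirical distribution and so retains its noise. Seen through $n$ samples, this noise inflates the variance of each count by a factor of about $1+n/N$. An additive statistic detects the inflation once $(n/N)^2N^{1/3}$ is large.

\medskip
\noindent\textbf{Local Search.} The second-order analysis compares $q$ only with an explicit random family of competitors. We modify this family so that it can be sampled with a Markov chain that is not required to mix. We then move to a better competitor for as long as we find one. The point where the search stops need not be close to the global maximum, but it satisfies the same inequality.

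\subsection{Related Work}
The closest works are \cite{ADOS17,HS21,Han21}, described above. Hao and Orlitsky applied the competitive analysis to further properties \cite{HO19} and gave a distribution-dependent version \cite{HO20}. The joint PML of several distributions is studied in \cite{Ach18,CSS19}, and approximation algorithms appear in \cite{CSS19,ACSS21,CJSS22}. Competitive sample complexity was considered earlier for classification and closeness testing \cite{ADJ12}. Our bound on $a_{N/2}$ is a conditional relative of the covering lemma of \cite{HS21} and of the pattern redundancy bound of \cite{ADJ13}.

The first-order bound $a_n\le(n/N)a_N$ goes back to Csisz\'ar \cite{Csi84}. The rate $(n/N)^2$ is known for sampling without replacement \cite{Sta78}, for mean-field systems \cite{Lac23}, and for permutation mixtures \cite{HN24}; see also \cite{AL26}. Like \cite{Lac23}, we use a recursion between consecutive marginals. Kortchemski \cite[Lemma 3.1]{Kor26} obtains this rate for exchangeable laws with a strongly log-concave generating polynomial. That hypothesis fails in our setting: the profile $\{3,1\}$ on two symbols gives $x^3y+xy^3$. For an exact maximizer, our hypothesis amounts to the weaker condition that Anari et al.\ \cite{AJK22} call entropic independence.

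Conditioning on a noisy observation in order to remove correlations is a known device \cite{Eld20}. Our use of a Markov chain that has not mixed follows the locally stationary distributions of Liu et al.\ \cite{LMR24}. The starting point of our algorithm is a Kiefer--Wolfowitz mixture fit \cite{KW56} on a coarse grid of the kind used in \cite{HS21,CJSS22}.

\subsection{Organization}
Section \ref{sec:prelim} fixes the setting and Section \ref{sec:main} states the results. The upper bounds are proved in Section \ref{sec:upper}, the lower bound in Section \ref{sec:lower}, and the algorithmic result in Section \ref{sec:algorithm}. Appendix \ref{app:aux} lists the published tools that we use, and Appendix \ref{app:main} proves two lemmas that are stated in the body.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notations}
Logarithms are natural, $[k]=\{1,\dots,k\}$, and $x_+=\max\{x,0\}$. We write $D$, $I$ and $H$ for relative entropy, mutual information and entropy. The Poisson and binomial laws are $\Poi(\lambda)$ and $\Bin(n,x)$. The $m$-fold product of $q$ is $q^m$. If $X^N=(X_1,\dots,X_N)$ has law $\nu$, then $\nu_m$ is the law of $X^m$.

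An integer $d\ge1$ is fixed throughout. Unless stated otherwise, $c$ and $C$ denote positive constants that depend only on $d$. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ if also $b\lesssim a$. The competing estimator uses $n$ samples, the PML uses $N$, and
\begin{align*}
K\triangleq N^{d/(d+2)}.
\end{align*}

\subsection{Preliminaries}
Let $\calM_{k,d}$ be the set of all distributions on $[k]\times[d]$. An observation $(j,i)$ consists of a symbol $j$ and a label $i$. The usual setting is $d=1$. For $d\ge2$, an element of $\calM_{k,d}$ describes $d$ distributions on the same symbols, one for each label.

\begin{definition}[Profile]
For a sequence of observations, let $h_{ji}$ be the number of occurrences of $(j,i)$, and call $h_j=(h_{j1},\dots,h_{jd})$ the row of symbol $j$. The \emph{profile} is the multiset of nonzero rows. We write $\sfP_n(q)$ for the law of the profile of $n$ i.i.d.\ samples from $q$, and $\bP(q,\phi)$ for the probability that it gives to a profile $\phi$ of that length.
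\end{definition}

\begin{definition}[PML]
For $\beta\in(0,1]$, a \emph{$\beta$-approximate PML distribution} for $\phi$ is any $q\in\calM_{k,d}$ with $\bP(q,\phi)\ge\beta\max_{r\in\calM_{k,d}}\bP(r,\phi)$. If $\beta=1$, it is a \emph{PML distribution}.
\end{definition}

\begin{definition}[Estimable property]\label{def:estimable}
A \emph{symmetric property} is a map $F$ from $\calM_{k,d}$ to a space with a pseudo-metric $\rho$ that is invariant under permutations of $[k]$. It is \emph{$(n,\varepsilon,\delta)$-estimable} if some estimator $\widehat T$, possibly randomized, satisfies
\begin{align*}
\bP_{X^n\sim q^n}\big(\rho(\widehat T(X^n),F(q))>\varepsilon\big)\le\delta\qquad\text{for all }q\in\calM_{k,d}.
\end{align*}
\end{definition}

This covers real-valued properties, the sorted distribution under any norm, and, for $d\ge2$, distances between distributions.

\begin{definition}[Subsampled profile]
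Let $\phi$ be a profile of length $N\ge n$. Take any sequence with profile $\phi$ and keep $n$ of its positions, chosen uniformly without replacement. We write $\sfS_n(\phi)$ for the law of the resulting profile.
\end{definition}

Let $\nu$ be $q^N$ conditioned on having profile $\phi$. This law is exchangeable, so under it the profile of $X^n$ has law $\sfS_n(\phi)$, whatever $q$ is. By data processing,
\begin{align}\label{eq:dpi}
D(\sfS_n(\phi)\,\|\,\sfP_n(q))\le D(\nu_n\|q^n).
\end{align}

\section{Main Results}\label{sec:main}
Throughout this section $0<\delta\le1/3$, and $\phi$ is the profile of $N$ i.i.d.\ samples from $p$. No constant depends on $k$ or on the property.

\begin{theorem}\label{thm:upper}
There is $c>0$ for which the following holds. Let $F$ be an $(n,\varepsilon,\delta)$-estimable symmetric property on $\calM_{k,d}$, and suppose that
\begin{align*}
N\ge2n\qquad\text{and}\qquad \Big(\frac nN\Big)^2N^{d/(d+2)}\le c\log\frac1\delta .
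\end{align*}
Then for each $p\in\calM_{k,d}$, with probability at least $1-2\delta^{cN/n}$, every $\beta$-approximate PML distribution $q$ with $\beta\ge\delta^{cN/n}$ satisfies $\rho(F(q),F(p))\le2\varepsilon$.
\end{theorem}

The condition on $N$ is necessary, even if $2\varepsilon$ is relaxed to any constant multiple of $\varepsilon$.

\begin{theorem}\label{thm:lower}
For each $L\ge1$ there is $C=C(d,L)$ for which the following holds. Suppose that
\begin{align*}
N\ge Cn\qquad\text{and}\qquad \Big(\frac nN\Big)^2N^{d/(d+2)}\ge C\log\frac1\delta .
\end{align*}
Then there are $k$, $\varepsilon>0$, $p\in\calM_{k,d}$ and a real-valued $(n,\varepsilon,\delta)$-estimable symmetric property $F$ such that, with probability at least $0.9$, every PML distribution $q$ has $|F(q)-F(p)|>L\varepsilon$. If $d=1$, one can take $F(q)=\sum_jf(q_j)$ with $f$ $1$-Lipschitz, and $\delta=\exp(-n\varepsilon^2/4)$.
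\end{theorem}

Define the \emph{competitive sample complexity} $N_d(n,\delta)$ as the least $N_0\ge n$ such that, from any $N\ge N_0$ samples, the PML plug-in estimator has accuracy $2\varepsilon$ and failure probability at most $\delta$ for all $k$, $\varepsilon$, $p$ and all $(n,\varepsilon,\delta)$-estimable $F$. The two theorems determine it.

\begin{corollary}
For all $n\ge1$ and $\delta\le1/3$,
\begin{align*}
N_d(n,\delta)\asymp n+\Big(\frac{n^2}{\log(1/\delta)}\Big)^{\frac{d+2}{d+4}}.
\end{align*}
In particular, $N_1(n,1/3)\asymp n^{6/5}$.
\end{corollary}

Taking $d=1$ and $\delta=\exp(-n\varepsilon^2/4)$ gives \eqref{eq:high_accuracy}. For every $d$ the exponent $2(d+2)/(d+4)$ is below $2$, whereas a union bound over all joint profiles gives the exponent $d+1$.

Two limits on the scope should be noted. The theorem of \cite{HS21} allows the likelihood to be maximized over an arbitrary class of distributions. Our proof needs the class to contain the reweightings of its members, so we work with the full simplex. Also, Theorem \ref{thm:lower} concerns the PML and says nothing about other plug-in estimators.

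The main step toward Theorem \ref{thm:upper} does not involve profiles.

\begin{theorem}\label{thm:general}
Let $\calX$ be a finite set, and let $A\subseteq\calX^N$ be nonempty and invariant under permutations of the coordinates. Let $q$ be a distribution on $\calX$ such that $q^N(A)\ge\beta\,r^N(A)$ for every distribution $r$, and let $\nu=q^N(\,\cdot\mid A)$. Then, for an absolute constant $C$ and all $n\le N/2$,
\begin{align}\label{eq:general}
D(\nu_n\|q^n)\le C\Big(\frac nN\Big)^2D\big(\nu_{\lfloor N/2\rfloor}\,\big\|\,q^{\lfloor N/2\rfloor}\big)+\frac{8n}N\log\frac1\beta .
\end{align}
The relative entropy on the right is at most $\log(1/q^N(A))$.
\end{theorem}

If $A$ is a single type class and $\beta=1$, then $q$ is the empirical distribution and $\nu_n$ is sampling without replacement. In that case the two-sided bounds of Stam \cite{Sta78} show that \eqref{eq:general} is sharp up to the constant for all $2\le n\le N/2$. Theorem \ref{thm:general} also gives a bound for each distribution separately.

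\begin{corollary}\label{cor:entropy}
Let $F$ be $(n,\varepsilon,\delta)$-estimable, let $N\ge2n$, and let $q$ be a PML distribution. Then
\begin{align*}
\bP\big(\rho(F(q),F(p))>2\varepsilon\big)\le\delta^{N/(40n)}+C\Big(\frac nN\Big)^2\frac{H(\sfP_N(p))}{\log(1/\delta)}.
\end{align*}
\end{corollary}

We turn to computation, for $d=1$. At $N\asymp n^{6/5}$ and constant $\delta$, Theorem \ref{thm:upper} requires an $\exp(-O(N^{1/6}))$-approximate PML distribution, which the algorithms of \cite{CSS19,ACSS21,CJSS22} do not guarantee. We avoid this requirement.

\begin{theorem}\label{thm:algorithm}
Let $d=1$. There is a randomized algorithm that takes $k$ and $\phi$, runs in time polynomial in $N$ and $\log k$, and lists the nonzero entries of a distribution $q\in\calM_{k,1}$ with the following guarantee. If
\begin{align*}
N\ge Cn\qquad\text{and}\qquad\Big(\frac nN\Big)^2N^{1/3}\log^2N\le c\log\frac1\delta,
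\end{align*}
then for every $(n,\varepsilon,\delta)$-estimable symmetric property $F$ and every $p\in\calM_{k,1}$,
\begin{align*}
\bP\big(\rho(F(q),F(p))>2\varepsilon\big)\le\delta^{N/(40n)}+5/N .
\end{align*}
In particular, $N=O((n\log n)^{6/5})$ samples suffice when $\delta=1/3$.
\end{theorem}

\section{Second-Order Analysis of PML}\label{sec:upper}
This section proves Theorems \ref{thm:upper} and \ref{thm:general} and Corollary \ref{cor:entropy}. The only place where the combinatorics of profiles enters is the following lemma, proved in Appendix \ref{app:half}.

\begin{lemma}[Half-sample lemma]\label{lemma:half}
For each $N\ge2$ there is a measure $Q$ of total mass at most $1$ on the profiles of length $N$, depending only on $N$ and $d$, with the following property. If $q\in\calM_{k,d}$, $\bP(q,\phi)>0$, and $\nu$ is $q^N$ conditioned on having profile $\phi$, then
\begin{align*}
D\big(\nu_{\lfloor N/2\rfloor}\,\big\|\,q^{\lfloor N/2\rfloor}\big)\le CK+2\log\frac{Q(\phi)}{\bP(q,\phi)} .
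\end{align*}
\end{lemma}

\subsection{Warmup: Subsampling and a First-Order Bound}
We first reduce property estimation to a bound on the left side of \eqref{eq:dpi}.

\begin{lemma}\label{lemma:reduction}
Let $F$ be $(n,\varepsilon,\delta)$-estimable with $\delta\le1/3$, and let $\phi\sim\sfP_N(p)$ with $N\ge n$. With probability at least $1-\delta^{N/(40n)}$, every $q\in\calM_{k,d}$ with $D(\sfS_n(\phi)\|\sfP_n(q))<\frac1{20}\log\frac1\delta$ satisfies $\rho(F(q),F(p))\le2\varepsilon$.
\end{lemma}
\begin{proof}
Let $\widehat T$ be as in Definition \ref{def:estimable}. Given a profile $\psi$ of length $n$, apply $\widehat T$ to a uniformly random sequence over $[k]\times[d]$ with profile $\psi$. Let $g(\psi)$ be the probability that the result is within $\varepsilon$ of $F(p)$. If $\psi\sim\sfP_n(q)$, the random sequence is an i.i.d.\ sample from a copy of $q$ whose symbols have been permuted at random. By symmetry of $F$ and the triangle inequality,
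\begin{align*}
\bE_{\sfP_n(p)}[g]\ge1-\delta,\qquad\text{and}\qquad \bE_{\sfP_n(q)}[g]\le\delta\ \text{ whenever }\rho(F(q),F(p))>2\varepsilon .
\end{align*}

The variable $U=\bE_{\sfS_n(\phi)}[g]$ is a U-statistic of order $n$. As in \cite{Hoe63}, it is an average, over all orderings of the sample, of means of $r=\lfloor N/n\rfloor$ independent terms with values in $[0,1]$. Jensen's inequality gives $\bE e^{tr(1-U)}\le(1-\delta+\delta e^t)^r$ for $t\ge0$. Take $e^t=(1-\delta)/\delta$, and note that $4\delta(1-\delta)\le\delta^{1/10}$ for $\delta\le1/3$. Then
\begin{align*}
\bP(U\le1/2)\le(4\delta(1-\delta))^{r/2}\le\delta^{N/(40n)} .
\end{align*}
If $U>1/2$ and $\bE_{\sfP_n(q)}[g]\le\delta$, then by data processing $D(\sfS_n(\phi)\|\sfP_n(q))$ is at least the relative entropy between coins of biases $1/2$ and $\delta$. This equals $-\frac12\log(4\delta(1-\delta))\ge\frac1{20}\log\frac1\delta$.
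\end{proof}

Now let $A\subseteq\calX^N$ be invariant under permutations of the coordinates, let $q$ be any distribution with $q^N(A)>0$, and let $X^N\sim\nu=q^N(\,\cdot\mid A)$. We may shrink $\calX$ to the support of $q$. Put $a_0=0$ and
\begin{align*}
a_m\triangleq D(\nu_m\|q^m),\qquad b_m\triangleq a_{m+1}-a_m=\bE\, D\big(\Law(X_{m+1}\mid X^m)\,\|\,q\big).
\end{align*}
By exchangeability,
\begin{align}\label{eq:second_difference}
b_m-b_{m-1}=I(X_m;X_{m+1}\mid X^{m-1})\ge0 .
\end{align}
So $a_m$ is nondecreasing and convex, and $a_n\le(n/N)a_N=(n/N)\log(1/q^N(A))$. For $d=1$ there are at most $\exp(3\sqrt N)$ profiles, so the PML has $a_N\lesssim\sqrt N$ with high probability. Lemma \ref{lemma:reduction} now gives the bound $N=O(n^2)$ of \cite{ADOS17}. To improve it, we show that $b_m$ grows at least linearly in $m$.

\subsection{A Recursion for the Increments: Proof of Theorem \ref{thm:general}}\label{subsec:recursion}
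Keep the notation above, with $q$ still arbitrary. Fix $1\le m\le N/400$, and set
\begin{align*}
t_m=\sqrt{m/N}\le1/20,\qquad \ell=\lceil\sqrt{mN}\,\rceil,\qquad \pi(\,\cdot\mid X^m)=\Law(X_{m+1}\mid X^m).
\end{align*}
Given $X^N$, draw $Z=(Z_1,\dots,Z_\ell)$ i.i.d.\ from $\pi(\,\cdot\mid X^m)$. Let $W$ be any finite-valued random variable that determines $Z$ and is conditionally independent of $X^N$ given $X^m$. In this section we only need $W=Z$; the general case is used in Section \ref{sec:algorithm}. Define a competitor of $q$, its gain in log-likelihood, and an error term:
\begin{align}\label{eq:competitor}
q_W=\frac{q+\Law(X_{m+1}\mid W)}2,\qquad \Gamma=\log\frac{q_W^N(A)}{q^N(A)},\qquad \iota=\sum_{i=1}^mI(X_i;W\mid X_{-i},Z).
\end{align}
Here $X_{-i}$ is $X^m$ with its $i$-th coordinate removed. Note that $\iota=0$ when $W=Z$.

\begin{lemma}\label{lemma:step}
We have $\displaystyle b_m\le(1+16t_m)\,m\,(b_m-b_{m-1})+2t_mb_m+\frac{4\,\bE[\Gamma]}N+\iota$.
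\end{lemma}
\begin{proof}
Let
\begin{align*}
J=\bE\,D(\Law(X^m\mid W)\,\|\,q^m)=a_m+I(X^m;W),\qquad \kappa=\bE\,D(\Law(X_{m+1}\mid W)\,\|\,q).
\end{align*}
We prove three inequalities.

\emph{Step 1: a bound on $J$.} Apply the chain rule, and then condition each term on all the other coordinates, which can only increase it. This gives
\begin{align*}
J\le\sum_{i=1}^m\bE\,D(\Law(X_i\mid X_{-i},W)\,\|\,q)=mb_{m-1}+\sum_{i=1}^mI(X_i;Z\mid X_{-i})+\iota .
\end{align*}
The $Z_s$ are independent given $X^m$, so $I(X_i;Z\mid X_{-i})\le\sum_sI(X_i;Z_s\mid X_{-i})$. Each pair $(X^m,Z_s)$ has law $\nu_{m+1}$, so by \eqref{eq:second_difference} each summand equals $b_m-b_{m-1}$. Hence
\begin{align}\label{eq:step1}
J\le mb_{m-1}+m\ell\,(b_m-b_{m-1})+\iota .
\end{align}

\emph{Step 2: given $W$, little correlation remains.} Since $\Law(X_{m+1}\mid X^m,W)=\pi(\,\cdot\mid X^m)$,
\begin{align*}
b_m-\kappa=H(X_{m+1}\mid W)-H(X_{m+1}\mid X^m).
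\end{align*}
Given $X^m$, the variables $X_{m+1},Z_1,\dots,Z_\ell$ are i.i.d. Therefore, for every $s\in[\ell]$,
\begin{align*}
b_m-\kappa\le H(X_{m+1}\mid Z^{s-1})-H(X_{m+1}\mid X^m)=I(Z_s;X^m\mid Z^{s-1}).
\end{align*}
The sum of the right side over $s$ is $I(X^m;Z)\le J$. Thus
\begin{align}\label{eq:step2}
b_m\le\kappa+J/\ell .
\end{align}

\emph{Step 3: a large $\kappa$ forces a gain in likelihood.} Fix a value of $W$. Let $\mu=\Law(X^N\mid W)$, $q'=\Law(X_{m+1}\mid W)$ and $r=q_W/q=(1+q'/q)/2$. Under $\mu$, each of $X_{m+1},\dots,X_N$ has law $q'$. Also $\bE_\nu\prod_{i\le N}r(X_i)=e^\Gamma$. Two applications of Lemma \ref{lemma:DV} give
\begin{align*}
\bE_\mu\sum_{i=1}^N\log r(X_i)&\le D(\mu\|\nu)+\Gamma,\\
-\bE_\mu\sum_{i=1}^m\log r(X_i)&\le D(\mu_m\|q^m)+m\log\bE_q[1/r].
\end{align*}
The left sides add up to $(N-m)\bE_{q'}[\log r]$. Since $r\ge\sqrt{q'/q}$, we have $\bE_{q'}[\log r]\ge\frac12D(q'\|q)$. Moreover,
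\begin{align*}
\log\bE_q[1/r]\le\bE_q[1/r]-1=\sum_x\frac{(q(x)-q'(x))^2}{2(q(x)+q'(x))}\le\sum_x\big(\sqrt{q(x)}-\sqrt{q'(x)}\big)^2\le D(q'\|q).
\end{align*}
It follows that $\frac{N-3m}2D(q'\|q)\le D(\mu\|\nu)+D(\mu_m\|q^m)+\Gamma$. Now average over $W$. We have $\bE\,D(\mu\|\nu)=I(X^N;W)=I(X^m;W)\le J$ and $N-3m\ge N/2$, so
\begin{align}\label{eq:step3}
\kappa\le\frac{8J+4\,\bE[\Gamma]}N .
\end{align}

By \eqref{eq:step2} and \eqref{eq:step3}, $b_m\le\alpha J+4\bE[\Gamma]/N$ with $\alpha=1/\ell+8/N$. Substitute \eqref{eq:step1}, and use $b_{m-1}\le b_m$ together with $\alpha\le1$, $\alpha m\le t_m+8t_m^2\le2t_m$ and $\alpha\ell\le1+16t_m$.
\end{proof}

\begin{lemma}\label{lemma:recursion}
Let $\gamma\ge0$, and suppose that for every $1\le m\le N/400$,
\begin{align}\label{eq:recursion}
b_m\le(1+16t_m)\,m\,(b_m-b_{m-1})+2t_mb_m+4\gamma/N .
\end{align}
Then $a_n\le C(n/N)^2a_{\lfloor N/2\rfloor}+8\gamma n/N$ for all $n\le N/2$, with an absolute constant $C$.
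\end{lemma}
\begin{proof}
Let $m_0=\lfloor N/400\rfloor$. If $n>m_0$, the claim follows from $a_n\le a_{\lfloor N/2\rfloor}$. Let $n\le m_0$, and put $v_m=b_m-8\gamma/N$. This sequence is nondecreasing, and
\begin{align*}
a_n\le nb_{n-1}=nv_{n-1}+8\gamma n/N .
\end{align*}
So we may assume $v_{n-1}>0$. For $n\le m\le m_0$, inequality \eqref{eq:recursion} gives
\begin{align*}
m(v_m-v_{m-1})\ge\frac{(1-2t_m)b_m-4\gamma/N}{1+16t_m}\ge\frac{1-2t_m}{1+16t_m}\,v_m\ge(1-18t_m)v_m .
\end{align*}
Hence $v_{m-1}\le v_m\exp(-1/m+18/\sqrt{mN})$. We have $\sum_{m=n}^{m_0}1/m\ge\log((m_0+1)/n)$ and $\sum_{m\le m_0}18/\sqrt{mN}\le2$. Multiplying the inequalities gives $v_{n-1}\le400e^2(n/N)\,b_{m_0}$. Finally, $b_{m_0}\le a_{\lfloor N/2\rfloor}/(\lfloor N/2\rfloor-m_0)\le3a_{\lfloor N/2\rfloor}/N$, because $b_m$ is nonnegative and nondecreasing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
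Take $W=Z$. By hypothesis $\Gamma\le\log(1/\beta)$, so Lemma \ref{lemma:step} gives \eqref{eq:recursion} with $\gamma=\log(1/\beta)$. Apply Lemma \ref{lemma:recursion}. The last claim of the theorem is $a_{\lfloor N/2\rfloor}\le a_N$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:upper} and Corollary \ref{cor:entropy}}
Let $u=c\,(N/n)\log(1/\delta)$, so that $\log(1/\beta)\le u$. Since $Q$ has mass at most $1$, the inequality $Q(\phi)\le e^u\bP(p,\phi)$ fails with probability at most $e^{-u}=\delta^{cN/n}$. When it holds, every $\beta$-approximate PML distribution $q$ has $Q(\phi)\le e^{2u}\bP(q,\phi)$. Let $A$ be the set of sequences with profile $\phi$. By \eqref{eq:dpi}, Theorem \ref{thm:general} and Lemma \ref{lemma:half},
\begin{align*}
D(\sfS_n(\phi)\|\sfP_n(q))\lesssim\Big(\frac nN\Big)^2(K+u)+\frac nN\,u\le3c\log\frac1\delta .
\end{align*}
The implied constant does not depend on $c$. If $c\le1/40$ is small enough, the left side is below $\frac1{20}\log\frac1\delta$, and Lemma \ref{lemma:reduction} proves Theorem \ref{thm:upper}.

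For Corollary \ref{cor:entropy}, Theorem \ref{thm:general} and the inequality $\bP(q,\phi)\ge\bP(p,\phi)$ give
\begin{align*}
D(\sfS_n(\phi)\|\sfP_n(q))\le C\Big(\frac nN\Big)^2\log\frac1{\bP(p,\phi)} .
\end{align*}
The logarithm has mean $H(\sfP_N(p))$. Apply Markov's inequality and Lemma \ref{lemma:reduction}. \qed

\section{Overfitting of PML: Proof of Theorem \ref{thm:lower}}\label{sec:lower}
We choose a large constant $B$ and then a small constant $c_1$, both depending only on $d$. The constant $C$ of the theorem is chosen last. In this section, constants hidden in $\lesssim$ do not depend on $B$, $c_1$ or $C$. The hypotheses imply $K\ge C$ and $n\ge\sqrt{CN}$, so $n$ and $N$ may be assumed large.

\subsection{Construction}
Let
\begin{align*}
k=2\lfloor c_1K\rfloor,\qquad x_0=\frac1{kd},\qquad \sigma=\sqrt{\frac{x_0}N},\qquad \Delta=B\sigma .
\end{align*}
Note that $k\sigma^2=1/(dN)$ and $Nx_0\ge N^{2/(d+2)}/(2c_1d)$. We distinguish two cases and define a number $\tau$ and a function $u$ in each.
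\begin{itemize}
\item \emph{Dense case}, $nx_0\ge1$: let $\tau=\frac1{16}\sqrt{n/x_0}$ and $u(y)=-\tau^{-1}\cos(\tau(y-x_0))$.
\item \emph{Sparse case}, $nx_0<1$: let $\tau=n$ and $u(y)=(y-1/n)_+$.
\end{itemize}
For $d=1$ we are always in the dense case, since $n\ge\sqrt N\ge k$. In both cases $\tau\sigma\le\sqrt{n/N}\le C^{-1/2}$. Also $\tau/\sqrt N$ can be made arbitrarily large by increasing $C$, because $nK/N\ge C$ and $n^2/N\ge C$. Define
\begin{align*}
f(x)=\bE\,u(\Bin(n,x)/n),\qquad G(q)=\sum_{j=1}^kf(q_{j1}).
\end{align*}

Next we define $p$. Let $R=\lfloor x_0/(2\Delta)\rfloor\ge\sqrt{Nx_0}/(4B)$, and call $v\in[R]^d$ \emph{good} if $\cos(\tau\Delta v_1)\ge1/2$. The good values of $v_1$ come in runs of length at least $\pi/(3\tau\Delta)-1$, the first of which starts at $1$. The gaps between runs have length at most $4\pi/(3\tau\Delta)+1$. As $\tau\Delta\le1/10$ for large $C$, at least $R^d/6$ vectors are good. If $c_1$ is small, this is at least $k/2$. Pick $k/2$ good vectors $v$, and let the rows $p_1,\dots,p_k$ of $p$ be the points
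\begin{align*}
(x_0,\dots,x_0)\pm\Delta v .
\end{align*}
The entries of $p$ lie in $[x_0/2,3x_0/2]$, each column sums to $1/d$, and distinct rows are at Euclidean distance at least $\Delta$.

\begin{lemma}\label{lemma:f}
On $[0,1]$ we have $|f'|\le1$, $|f''|\le\tau$ and $|f'''|\le\tau^2$. Moreover, $f''(p_{j1})\ge\tau/15$ for all $j$.
\end{lemma}
\begin{proof}
In the sparse case $f(x)=((1-x)^n-1+nx)/n$, which gives the upper bounds. For $x\le3x_0/2$ we have $f''(x)=(n-1)(1-x)^{n-2}\ge\frac n2e^{-2nx_0}\ge n/15$.

In the dense case $f$ is the Bernstein polynomial of $u$, so $\|f^{(r)}\|_\infty\le\|u^{(r)}\|_\infty\le\tau^{r-1}$. Its second derivative is
\begin{align*}
f''(x)=\Big(1-\frac1n\Big)\bE\,u''\Big(\frac{Y+V}n\Big),
\end{align*}
where $Y\sim\Bin(n-2,x)$ and $V$ is an independent sum of two uniform variables on $[0,1]$. For $x\le3x_0/2$ we have $\bE|(Y+V)/n-x|\le\sqrt{x/n}+2/n\le4\sqrt{x_0/n}=1/(4\tau)$. The function $u''$ is $\tau^2$-Lipschitz and $u''(p_{j1})\ge\tau/2$. Hence $f''(p_{j1})\ge\frac12(\tau/2-\tau/4)=\tau/8$.
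\end{proof}

\subsection{Analysis}
\begin{lemma}\label{lemma:overfit}
With probability at least $0.9$, every PML distribution $q$ has $G(q)-G(p)\ge\tau/(200dN)$.
\end{lemma}
\begin{proof}
We use the following observation twice. Suppose that $x\le2x_0$ and that a random variable $Y$ satisfies
\begin{align}\label{eq:subbinomial}
\bE\,e^{tNY}\le(1-x+xe^t)^N\qquad\text{for all real }t .
\end{align}
Then $\bE\,e^{tN(Y-x)}\le e^{Nxt^2}$ for $|t|\le1$. The choice $t=\pm1/(N\sigma)$ gives
\begin{align}\label{eq:exp_moment}
\bE\exp(|Y-x|/\sigma)\le2e^2 .
\end{align}

\emph{Step 1: the empirical distribution is biased.} Let $\widehat p$ be the empirical distribution. Each $\widehat p_{ji}$ satisfies \eqref{eq:subbinomial} with $x=p_{ji}$. Put $\xi_j=\widehat p_{j1}-p_{j1}$. By Taylor's theorem and Lemma \ref{lemma:f},
\begin{align*}
G(\widehat p)-G(p)\ge\sum_jf'(p_{j1})\xi_j+\frac\tau{30}\sum_j\xi_j^2-\frac{\tau^2}6\sum_j|\xi_j|^3 .
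\end{align*}
The first sum has mean zero and variance at most $1/N$. By \eqref{eq:exp_moment}, the third sum has mean $\lesssim k\sigma^3\le\sigma/N$. For the second, write $N^2\sum_j\xi_j^2=\sum_{s,t\le N}\langle\zeta_s,\zeta_t\rangle$, where the $\zeta_s$ are i.i.d.\ centered indicator vectors with covariance at most $\mathrm{diag}(p_{j1})$. This double sum has mean at least $N/(2d)$. Its diagonal part has variance $\lesssim N$, and its off-diagonal part has variance at most $2N^2\sum_jp_{j1}^2\lesssim N^2/k$. By the inequalities of Chebyshev and Markov, with probability at least $0.97$,
\begin{align}\label{eq:empirical_bias}
G(\widehat p)-G(p)\ge-\frac{10}{\sqrt N}+\frac\tau{120dN}-O\Big(\tau\sigma\cdot\frac\tau N\Big)\ge\frac\tau{150dN}.
\end{align}
The last inequality holds for large $C$.

\emph{Step 2: most empirical rows are isolated.} Call $j$ \emph{displaced} if $\|\widehat p_j-p_j\|>\Delta/4$. Call the row $\widehat p_j$ \emph{crowded} if $\|\widehat p_j-\widehat p_l\|<\Delta/4$ for some $l\ne j$. Rows that are not displaced are at least $\Delta/2$ apart, so each displaced row crowds at most one of them. Hence there are at most twice as many crowded rows as displaced ones. The expected number of displaced rows is $\lesssim k/B^2$. By \eqref{eq:exp_moment}, some entry of $\widehat p$ exceeds $2x_0$ with probability at most $2e^2kd\exp(-\sqrt{Nx_0}/2)$, which is small. So with probability at least $0.98$, all entries of $\widehat p$ are at most $2x_0$ and the number of crowded rows is $\lesssim k/B^2$. Fix such a sample.

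\emph{Step 3: the PML stays close to the empirical distribution.} Let $q$ be a PML distribution, and let $\nu$ be $q^N$ conditioned on the observed profile. Let $Y$ be the empirical distribution of a sequence drawn from $\nu$. Its rows $Y_1,\dots,Y_k$ are a random rearrangement of $\widehat p_1,\dots,\widehat p_k$. Multiplying $q_{ji}$ by $e^t$ and renormalizing changes the likelihood by the factor
\begin{align*}
\bE_\nu\big[e^{tNY_{ji}}\big]\big/(1-q_{ji}+q_{ji}e^t)^N ,
\end{align*}
which is at most $1$. So $Y_{ji}$ satisfies \eqref{eq:subbinomial} with $x=q_{ji}$. Equality holds at $t=0$, so the derivatives agree there and $\bE_\nu Y_{ji}=q_{ji}$. In particular $q_{ji}\le2x_0$, and \eqref{eq:exp_moment} applies.

Let $Y'$ be an independent copy of $Y$, and let $V_j=\|Y_j-Y_j'\|$. Then $\bE V_j^4\lesssim\sigma^4$. If $0<V_j<\Delta/4$, then $Y_j$ is a crowded row. Therefore
\begin{align*}
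\bE V_j^2\le\frac{16\,\bE V_j^4}{\Delta^2}+\sqrt{\bE V_j^4\cdot\nu(Y_j\text{ is crowded})}\lesssim\frac{\sigma^2}{B^2}+\sigma^2\sqrt{\nu(Y_j\text{ is crowded})}.
\end{align*}
The probabilities $\nu(Y_j\text{ is crowded})$ add up to the number of crowded rows. By Cauchy--Schwarz, $\sum_j\bE V_j^2\lesssim k\sigma^2/B$. Since $G(Y)=G(\widehat p)$ and $\bE_\nu Y=q$, Taylor's theorem gives
\begin{align*}
|G(\widehat p)-G(q)|=\Big|\sum_j\bE_\nu\big[f(Y_{j1})-f(q_{j1})\big]\Big|\le\frac\tau2\sum_j\mathrm{Var}_\nu(Y_{j1})\lesssim\frac\tau{BN}.
\end{align*}
For large $B$ this is at most $\tau/(600dN)$. Together with \eqref{eq:empirical_bias}, this proves the lemma.
\end{proof}

It remains to turn $G$ into an estimable property. Below, $c_2>0$ depends only on $d$, and $h_{ji}$ denotes the counts in a sample of size $n$.

In the dense case take $F=G$. The statistic $\sum_ju(h_{j1}/n)$ is unbiased for $F$ under every distribution, and changing one observation moves it by at most $2/n$. By Lemma \ref{lemma:concentration}(a), its error exceeds $\varepsilon=2\sqrt{\log(1/\delta)/n}$ with probability at most $2\delta^2\le\delta$. On the event of Lemma \ref{lemma:overfit},
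\begin{align*}
F(q)-F(p)\ge c_2\frac{\sqrt{nK}}N\ge c_2\sqrt{\frac{C\log(1/\delta)}n}>L\varepsilon
\end{align*}
for large $C$. This also proves the statement for $d=1$.

In the sparse case take $F=\sqrt{nG}$. The statistic $T=\sum_j(h_{j1}-1)_+$ has mean $nG$. Deleting one observation lowers $T$ by $0$ or $1$, and at most $2T$ observations lower it. So Lemma \ref{lemma:concentration}(b) applies. If $|\sqrt T-\sqrt{\bE T}|>\varepsilon$, then $t=|T-\bE T|$ satisfies $t^2/(\bE T+t)>\varepsilon^2/2$, and this has probability at most $2e^{-\varepsilon^2/8}$. Thus $F$ is $(n,\varepsilon,\delta)$-estimable with $\varepsilon=4\sqrt{\log(1/\delta)}$. Since $f(x)\le nx^2/2$, we have $nG(p)\le2n^2/k$. On the event of Lemma \ref{lemma:overfit}, using $k\le N$,
\begin{align*}
F(q)-F(p)\ge\sqrt{\frac{2n^2}k+\frac{n^2}{200dN}}-\sqrt{\frac{2n^2}k}\ge c_2\frac{n\sqrt K}N\ge c_2\sqrt{C\log\frac1\delta}>L\varepsilon
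\end{align*}
for large $C$. This completes the proof of Theorem \ref{thm:lower}. \qed

\section{A Polynomial-Time Estimator}\label{sec:algorithm}
This section proves Theorem \ref{thm:algorithm}. Here $d=1$, $N$ is large, $k\ge2$, and $A$ is the set of sequences with the observed profile $\phi$. The proof of Theorem \ref{thm:general} used optimality of $q$ only against the competitors $q_W$. For $W=Z$ we do not know how to compute $q_W$. We therefore add information to $W$, enough to make $q_W$ computable while keeping $\iota$ negligible.

\subsection{Estimator Construction}
Replace $k$ by $\min\{k,N^3+1\}$, and fix counts $h_1,\dots,h_k$ with profile $\phi$.
\begin{enumerate}
\item \emph{Starting point.} Let $\Lambda$ consist of the numbers $k^{-1}(1+N^{-1/3})^i$, $i\ge0$, up to the first one that is at least $N$. Find a distribution $\widehat w$ on $\Lambda$ that maximizes the concave function
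\begin{align*}
w\mapsto\sum_{j=1}^k\log\sum_{\lambda\in\Lambda}w(\lambda)\,\bP(\Poi(\lambda)=h_j)
\end{align*}
to within $1$. Independently for each $j$, draw $\widehat\lambda_j\in\Lambda$ with probabilities proportional to $\widehat w(\lambda)\bP(\Poi(\lambda)=h_j)$. Let $q^{\rm init}=\widehat\lambda/\sum_j\widehat\lambda_j$, and start from $q_j=(1-\frac1N)q_j^{\rm init}+\frac1{Nk}$.

\item \emph{A proposal at level $m\le N/400$.} For the current $q$, draw $X^m$ and $Z$ as in Section \ref{subsec:recursion}. Consider the Gibbs sampler for $\Law(X^m\mid Z)$, which at each step resamples a uniformly chosen coordinate given the others. Draw $s$ uniformly from $\{0,\dots,T-1\}$, where $T=\lceil N^3\log k\rceil$. Run $s$ steps from $X^m$, call the result $\widetilde X$, and put
\begin{align*}
W=(Z,s,\widetilde X).
\end{align*}
The sampler is reversible, so $s$ fresh steps from $\widetilde X$ produce a draw from $\Law(X^m\mid W)$. One further draw from $\pi$ produces a sample from $\Law(X_{m+1}\mid W)$. Let $\widetilde q$ be the empirical distribution of $N^6k^2$ such samples, and propose
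\begin{align*}
q_j^+=\Big(1-\frac1N\Big)\frac{q_j+\widetilde q_j}2+\frac1{Nk}.
\end{align*}

\item \emph{Local search.} Let $B=N\log(Nk)$. In each round, generate $\lceil NB\rceil$ independent proposals at every level $1\le m\le N/400$. For each proposal, estimate $\log(\bP(q^+,\phi)/\bP(q,\phi))$ to within $1$. If some estimate is at least $2$, replace $q$ by that proposal and begin a new round. Otherwise output $q$.
\end{enumerate}

We explain why these steps take polynomial time. If $x\in[k]^m$ has counts $c_1,\dots,c_k$, then, up to a factor that does not depend on $x$,
\begin{align*}
\nu_m(x)\ \propto\ q^m(x)\cdot\mathrm{per}\left[\frac{q_j^{\,h_l-c_j}}{(h_l-c_j)!}\right]_{j,l\in[k]},
\end{align*}
where entries with $h_l<c_j$ are zero. For $m=0$, the permanent equals $\bP(q,\phi)$ up to a factor that does not depend on $q$. Also $\pi(z\mid x)\propto\nu_{m+1}(x,z)$, and $\Law(X^m\mid Z)$ has weights $\nu_m(x)\prod_{i\le\ell}\pi(Z_i\mid x)$.

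Thus every random choice in Step 2 is either uniform or a draw from $[k]$ whose probabilities can be computed to any inverse polynomial relative accuracy by Lemma \ref{lemma:JSV}. The same lemma supplies the estimates in Step 3. We stop the search after at most $B+1$ rounds, so there are polynomially many such operations. The actual run can therefore be coupled with an idealized run, in which all draws are exact and all estimates are accurate, so that the two agree with probability at least $1-1/(2N)$.

\subsection{Estimator Analysis}
The starting point has the following guarantee, proved in Appendix \ref{app:start}.

\begin{lemma}\label{lemma:start}
Let $k\le N^3+1$, $p\in\calM_{k,1}$ and $\phi\sim\sfP_N(p)$. With probability at least $1-2/N$, we have $\bP(q^{\rm init},\phi)\ge\exp(-CN^{1/3}\log^2N)\,\bP(p,\phi)$.
\end{lemma}

\begin{lemma}\label{lemma:search}
With probability at least $1-1/N$, the output $q$ has $\bP(q,\phi)\ge\bP(q^{\rm init},\phi)/4$ and satisfies \eqref{eq:recursion} with $\gamma=11$ for all $1\le m\le N/400$.
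\end{lemma}
\begin{proof}
We first bound $\iota$. Given $Z$, let $Y_0,Y_1,\dots$ be the stationary Gibbs sampler, and put $I_s=I(Y_0;Y_s\mid Z)$. The state $Y_{s+1}$ is generated from $Z$, a uniform index $i$, and the coordinates $Y_{s,-i}$. By data processing,
\begin{align*}
I_{s+1}\le\frac1m\sum_{i=1}^mI(Y_0;Y_{s,-i}\mid Z)=I_s-\frac1m\sum_{i=1}^mI(Y_0;Y_{s,i}\mid Y_{s,-i},Z).
\end{align*}
By reversibility, given $Z$ and $s$, the pair $(\widetilde X,X^m)$ has the law of $(Y_0,Y_s)$. Averaging over $s$ gives
\begin{align*}
\iota\le\frac mT\sum_{s=0}^{T-1}(I_s-I_{s+1})\le\frac{mI_0}T\le\frac{m^2\log k}T\le\frac1N .
\end{align*}

Now consider the idealized run. The likelihood $\bP(\cdot,\phi)$ is a homogeneous polynomial of degree $N$ with nonnegative coefficients. So the first iterate loses at most a factor $(1-1/N)^{-N}\le4$ against $q^{\rm init}$. Every iterate has entries at least $1/(Nk)$, and hence log-likelihood in $[-B,0]$. Each accepted proposal raises the log-likelihood by at least $1$, so the search does end within $B+1$ rounds.

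Suppose that in some round $\bE[\Gamma]>10$ at some level $m$. Since $\Gamma\le B$, we have $\bP(\Gamma>9)\ge1/B$. So some proposal of this round has $\Gamma>9$, except with probability $e^{-N}$. By Hoeffding's inequality, except with probability $e^{-N}$, its vector $\widetilde q$ is within $1/(N^2k)\le q_j/N$ of $\Law(X_{m+1}\mid W)$ in each coordinate $j$. Then $q^+\ge(1-1/N)^2q_W$ coordinatewise, and
\begin{align*}
\bP(q^+,\phi)\ge e^{-3}\,\bP(q_W,\phi)\ge e^6\,\bP(q,\phi).
\end{align*}
The search therefore does not end in this round.

Hence, except with probability $2(B+1)e^{-N}\le1/(2N)$, the output of the idealized run has $\bE[\Gamma]\le10$ at every level. Lemma \ref{lemma:step} and the bound $\iota\le1/N$ then give \eqref{eq:recursion} with $\gamma=11$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:algorithm}]
First suppose that the original alphabet size is at most $N^3+1$. With probability at least $1-1/N$ we have $Q(\phi)\le N\,\bP(p,\phi)$. By Lemmas \ref{lemma:start} and \ref{lemma:search}, with probability at least $1-4/N$ the output satisfies both \eqref{eq:recursion} and $\log(Q(\phi)/\bP(q,\phi))\lesssim N^{1/3}\log^2N$. On this event, \eqref{eq:dpi} and Lemmas \ref{lemma:half} and \ref{lemma:recursion} give
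\begin{align}\label{eq:algorithm_final}
D(\sfS_n(\phi)\|\sfP_n(q))\lesssim\Big(\frac nN\Big)^2N^{1/3}\log^2N+\frac nN .
\end{align}

For a larger alphabet, merge the symbols with $p_j<N^{-3}$ into groups of mass between $N^{-3}$ and $2N^{-3}$, with at most one lighter group left over. The merged distribution $p'$ has at most $N^3+1$ symbols. The probability that two of the $N$ observations fall in the same group is at most $1/N$, so $\sfP_N(p)$ and $\sfP_N(p')$ are within $1/N$ in total variation. The algorithm and the event \eqref{eq:algorithm_final} depend on the sample only through $\phi$. So in all cases \eqref{eq:algorithm_final} holds with probability at least $1-5/N$.

Under the hypotheses of the theorem, \eqref{eq:algorithm_final} puts the relative entropy below $\frac1{20}\log\frac1\delta$. Lemma \ref{lemma:reduction} finishes the proof.
\end{proof}

\appendix
\section{Auxiliary Lemmas}\label{app:aux}
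\begin{lemma}[Donsker--Varadhan inequality]\label{lemma:DV}
For distributions $\mu,\nu$ and a real function $g$ on a finite set, $\bE_\mu[g]\le D(\mu\|\nu)+\log\bE_\nu[e^g]$.
\end{lemma}

\begin{lemma}[Poissonization]\label{lemma:poisson}
The counts of $m\ge1$ i.i.d.\ samples from $q$ have the law of independent $\Poi(mq(x))$ variables conditioned on having sum $m$. This event has probability at least $1/(e\sqrt m)$. Hence the mean of a nonnegative function of the counts is at most $e\sqrt m$ times its mean under the Poisson law.
\end{lemma}

\begin{lemma}[Concentration \cite{McD89,MR06}]\label{lemma:concentration}
Let $T$ be a function of $n$ independent variables, and let $t>0$.
\begin{enumerate}
\item[(a)] If changing one variable changes $T$ by at most $a$, then $\bP(|T-\bE T|\ge t)\le2\exp(-2t^2/(na^2))$.
\item[(b)] Suppose that $T\ge0$ and that there are functions $T_i$, not depending on the $i$-th variable, with $0\le T-T_i\le1$ and $\sum_i(T-T_i)\le2T$. Then $\bP(|T-\bE T|\ge t)\le2\exp(-t^2/(4\bE T+4t))$.
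\end{enumerate}
\end{lemma}

\begin{lemma}[Approximating the permanent \cite{JSV04}]\label{lemma:JSV}
There is a randomized algorithm that, given a nonnegative rational square matrix and $\eta,\eta'\in(0,1)$, returns the permanent up to a factor $1\pm\eta$ with probability at least $1-\eta'$. Its running time is polynomial in the input length, $1/\eta$ and $\log(1/\eta')$.
\end{lemma}

\section{Proof of Main Lemmas}\label{app:main}
\subsection{Proof of Lemma \ref{lemma:half}}\label{app:half}
Let $\theta=N^{-2/(d+2)}$, so that $\theta N=\theta^{-d/2}=K$. Given half of the sample, each count is a constant plus a nearly Poisson variable. We dominate the laws of such variables by combinations of a fixed dictionary of distributions, and then count the ways of choosing from the dictionary.

\subsubsection{The dictionary}
Partition the nonnegative integers into consecutive bins, starting from $0$. The bin with left endpoint $s$ is $\{s,\dots,s+w\}$, where $w=\lfloor\theta^{1/4}s^{3/4}\rfloor$. The first bin is $\{0\}$, and
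\begin{align}\label{eq:width}
w\le w^4\le\theta x^3\qquad\text{for every }x\text{ in the bin}.
\end{align}
A bin with $w\le3$ contributes its point masses to the dictionary. A bin with $w\ge4$ contributes the seven distributions on it that are proportional to $1$ and to $1\pm z^r$ for $r=1,2,3$, where $z=(x-s)/w$.

Let $\Omega$ be the set of products of $d$ dictionary elements. Its members are laws for one row. For $\omega\in\Omega$, let $s_\omega$ be the sum of the left endpoints of its $d$ bins. Only the point mass at the zero row has $s_\omega=0$. A \emph{type} is a multiset of members of $\Omega$ with $s_\omega>0$ whose values $s_\omega$ add up to at most $N$.

We claim that the number $\mathcal T$ of types is at most $e^{CK}$. For $x\ge1$, the left endpoints in $[x,2x)$ are more than $\theta^{1/4}x^{3/4}$ apart, so there are at most $2(x/\theta)^{1/4}$ of them. Summing over dyadic ranges gives $|\{\omega:0<s_\omega\le x\}|\lesssim(x/\theta)^{d/4}$ for all $x>0$. Moreover $\mathcal T\le e^{\theta N}\prod_{s_\omega>0}(1-e^{-\theta s_\omega})^{-1}$. Since $-\log(1-e^{-a})=\int_a^\infty dy/(e^y-1)$,
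\begin{align*}
\log\mathcal T\le\theta N+\int_0^\infty\frac{|\{\omega:0<\theta s_\omega\le y\}|}{e^y-1}\,dy\lesssim\theta N+\theta^{-d/2}\int_0^\infty\frac{y^{d/4}}{e^y-1}\,dy\lesssim K .
\end{align*}

Choose a type uniformly at random and draw one row independently from each of its members. Define $Q(\phi)$ as the probability that these rows form the profile $\phi$.

\subsubsection{Dominating a shifted Poisson law}
Let $u$ be the mass function of $a+Y$, where $a\ge0$ is an integer and $Y\sim\Poi(\lambda)$. We claim that $u\le\overline u$ pointwise, for a nonnegative combination $\overline u$ of dictionary elements with total mass at most $1+\eta(a,\lambda)$, where
\begin{align}\label{eq:excess}
\eta(a,\lambda)\triangleq C\theta\Big(\lambda+\frac{a^3}{\max\{\lambda,1\}^2}\Big).
\end{align}
On bins with $w\le3$ take $\overline u=u$. Let $S=\{s,\dots,s+w\}$ be a bin with $w\ge4$.

If $\lambda<1$, let $\overline u$ equal the constant $u(S)$ on $S$. This adds mass $w\,u(S)$. By \eqref{eq:width}, the total added mass is at most $\theta\,\bE(a+Y)^3\lesssim\theta(a^3+\lambda)$.

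Now let $\lambda\ge1$. Write $\nabla u(x)=u(x)-u(x-1)$, $V_r=\sum_{x\in S}|\nabla^ru(x)|$ and $u_0=u(S)/(w+1)$. Then $|u-u_0|\le V_1$ on $S$. Let $P$ be the cubic polynomial that agrees with $u$ at $s,\dots,s+3$. Summing the identity $\nabla^4(u-P)=\nabla^4u$ four times gives $|u-P|\le w^3V_4$ on $S$. Write $P-u_0=\sum_{r=0}^3\alpha_rz^r$. The bin contains four points whose values of $z$ are at least $1/5$ apart, so Lagrange interpolation gives
\begin{align*}
\sum_{r=0}^3|\alpha_r|\le C_0(V_1+w^3V_4)
\end{align*}
for an absolute constant $C_0\ge1$. On $S$, define
\begin{align*}
\overline u=P+g,\qquad g=C_0w^3V_4+(C_0V_1-u_0)_+ .
\end{align*}
Then $\overline u\ge u$. Since $u_0+g\ge\sum_r|\alpha_r|$, the function $\overline u=u_0+g+\sum_r\alpha_rz^r$ is a nonnegative combination of $1$ and the functions $1\pm z^r$. The mass added on $S$ is at most
\begin{align*}
(w+1)(g+w^3V_4)\le4C_0w^4V_4+\sum_{x\in S}\big(2C_0w|\nabla u(x)|-u(x)\big)_+\lesssim w^4\sum_{x\in S}u(x)\left(\Big|\frac{\nabla^4u(x)}{u(x)}\Big|+\Big|\frac{\nabla u(x)}{u(x)}\Big|^4\right).
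\end{align*}
Here we used $(y-1)_+\le y^4$. Terms with $x<a$ vanish and are omitted.

At $x=a+Y$, the ratio $\nabla^4u/u$ is the fourth Charlier polynomial of $Y$, whose second moment is $24/\lambda^4$. The ratio $\nabla u/u$ equals $1-Y/\lambda$, whose eighth moment is $\lesssim\lambda^{-4}$. By \eqref{eq:width} and Cauchy--Schwarz, the total added mass is
\begin{align*}
\lesssim\theta\,\big(\bE(a+Y)^6\big)^{1/2}\lambda^{-2}\lesssim\theta\,(a+\lambda)^3\lambda^{-2}.
\end{align*}
This proves the claim.

\subsubsection{Bounding the relative entropy}
Let $M=\lfloor N/2\rfloor$ and $\lambda_{ji}=(N-M)q_{ji}$. For a sequence $x^M$ with counts $c_{ji}$, let $\bP(q,\phi\mid x^M)$ be the probability that appending $N-M$ samples from $q$ produces the profile $\phi$. By Lemma \ref{lemma:poisson}, this is at most $e\sqrt N$ times the probability that independent variables $c_{ji}+\Poi(\lambda_{ji})$ have profile $\phi$.

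Replace the law of each of these variables by its dominating combination, and expand the product. Each term of the expansion assigns a member of $\Omega$ to each symbol. The term gives probability zero to $\phi$ unless its members with $s_\omega>0$ form a type, and in that case it gives probability at most $\mathcal TQ(\phi)$. Therefore
\begin{align*}
\frac{\nu_M(x^M)}{q^M(x^M)}=\frac{\bP(q,\phi\mid x^M)}{\bP(q,\phi)}\le e\sqrt N\,\mathcal T\,\frac{Q(\phi)}{\bP(q,\phi)}\,\Psi(x^M),\qquad \Psi(x^M)\triangleq\prod_{j,i}\big(1+\eta(c_{ji},\lambda_{ji})\big).
\end{align*}
Take logarithms and average over $\nu_M$. Applying Lemma \ref{lemma:DV} to $2\log\Psi$, we get
\begin{align}\label{eq:self_bound}
D(\nu_M\|q^M)\le CK+\log\frac{Q(\phi)}{\bP(q,\phi)}+\frac12D(\nu_M\|q^M)+\frac12\log\bE_{q^M}[\Psi^2].
\end{align}

If $Y$ is Poisson with mean at most $\lambda$, then $\bE Y^3\lesssim\lambda+\lambda^3$ and $\bE Y^6\lesssim\lambda+\lambda^6$. By \eqref{eq:excess} and $\theta\le1$,
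\begin{align*}
\bE\big(1+\eta(Y,\lambda)\big)^2\le1+C\theta\lambda+C\theta^2\lambda^2\le e^{C'\theta\lambda}
\end{align*}
for a constant $C'$. Since $Mq_{ji}\le\lambda_{ji}$, Lemma \ref{lemma:poisson} gives $\log\bE_{q^M}[\Psi^2]\le\log(e\sqrt N)+C'\theta N\lesssim K$. The relative entropy in \eqref{eq:self_bound} is finite, so rearranging proves the lemma. \qed

\subsection{Proof of Lemma \ref{lemma:start}}\label{app:start}
For $\lambda\in[0,\infty)^k$, let $L_\lambda(\phi)$ be the probability that independent $\Poi(\lambda_j)$ counts have profile $\phi$. It depends only on the multiset of rates. By conditioning on the total count,
\begin{align}\label{eq:start1}
\bP(q^{\rm init},\phi)\ge L_{\widehat\lambda}(\phi),\qquad L_{Np}(\phi)\ge\frac{\bP(p,\phi)}{e\sqrt N}.
\end{align}
For a distribution $w$ on $\Lambda$, let $\overline L_w(\phi)=\bE_{\lambda\sim w^k}L_\lambda(\phi)$. Up to an additive term that does not depend on $w$, its logarithm is the objective in Step 1 of the algorithm.

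The vector $\widehat\lambda$ is a posterior sample given $h$ under the exchangeable prior $\widehat w^k$. So its multiset has density $L_\lambda(\phi)/\overline L_{\widehat w}(\phi)$ with respect to its prior law. Hence, with probability at least $1-1/N$,
\begin{align}\label{eq:start2}
L_{\widehat\lambda}(\phi)\ge\overline L_{\widehat w}(\phi)/N .
\end{align}

Let $\lambda_j'$ be the least element of $\Lambda$ that is at least $Np_j$, and let $w'$ be the empirical distribution of $\lambda_1',\dots,\lambda_k'$. Under $(w')^k$, the multiset of $\lambda'$ is a most likely one among at most $(k+1)^{|\Lambda|}$ multisets. Since $|\Lambda|\lesssim N^{1/3}\log N$,
\begin{align}\label{eq:start3}
\overline L_{\widehat w}(\phi)\ge e^{-1}\,\overline L_{w'}(\phi)\ge\exp(-CN^{1/3}\log^2N)\,L_{\lambda'}(\phi).
\end{align}

Finally, data processing for the $\chi^2$-divergence gives
\begin{align*}
\sum_\psi\frac{L_{Np}(\psi)^2}{L_{\lambda'}(\psi)}\le\exp\Big(\sum_{j=1}^k\frac{(Np_j-\lambda_j')^2}{\lambda_j'}\Big)\le\exp\big(1+N^{1/3}\big),
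\end{align*}
because the $j$-th term in the exponent is at most $1/k+N^{1/3}p_j$. By Lemma \ref{lemma:poisson} and Markov's inequality, with probability at least $1-1/N$,
\begin{align}\label{eq:start4}
L_{Np}(\phi)\le N^{3/2}\exp\big(2+N^{1/3}\big)\,L_{\lambda'}(\phi).
\end{align}
Combining \eqref{eq:start1}--\eqref{eq:start4} proves the lemma. \qed

\end{document}
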